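\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m^{\mathrm{an}}}
\newcommand{\BB}{\mathbb B}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\wt}{\widetilde}
\newcommand{\MM}{\mathfrak M}

\title{The Green--Griffiths--Lang conjecture for surfaces over $\C_p$}
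\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Guo, Hou and Xie have recently shown that every entire curve on a complex surface of general type lies in an algebraic curve. We prove the same statement for rigid analytic maps from $\mathbb G_m$ over $\C_p$, for every prime $p$. This settles the two-dimensional case of a conjecture of Javanpeykar and Vezzani over $\C_p$. In arbitrary dimension we prove degeneracy for entire curves tangent to a foliation by curves.
\end{abstract}

\section{Introduction}

To conclude that a rigid analytic object is algebraic, one normally needs to control it at infinity. In Oswal's non-archimedean definable Chow theorem \cite{Osw}, and in the Liouville theorem behind it, the control comes from definability in a tame structure. When the target is hyperbolic, its geometry is expected to supply this control with no assumption on the map. Over discretely valued fields this has been confirmed for Shimura varieties of abelian type by Oswal, Shankar and Zhu \cite{OSZ}, and for other Shimura varieties and period images, at large primes and under a good reduction hypothesis, by Bakker, Oswal, Shankar and Yao \cite{BOSY}.

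The general expectation is the non-archimedean form of the conjecture of Green--Griffiths \cite{GG} and Lang \cite{Lang}. Call a non-constant analytic map $\Gm\to X^\an$ an \emph{entire curve}; this includes maps from the affine line. Then no entire curve on a variety of general type should be Zariski dense. This is known for curves \cite{Ber} and for subvarieties of abelian and semi-abelian varieties \cite{Che,Mor1}. Related results cover surfaces dominating an elliptic curve \cite{Mor2}, varieties with hyperbolic reduction \cite{JV}, and moduli of curves \cite{Sun}. Over $\C$, the case of surfaces was proved by McQuillan \cite{McQ} when $c_1^2>c_2$, and in general by Guo, Hou and Xie \cite{GHX1}. Their proof takes limits of discs and studies invariant measures, and neither is available over a field that is not locally compact. Our main result is the $p$-adic counterpart of their theorem.

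\begin{theorem*}[Green--Griffiths--Lang for surfaces over $\C_p$, Corollary \ref{surfaces}]
Let $X$ be a smooth projective surface of general type over $\C_p$. Every entire curve on $X$ lies in a rational or elliptic curve.
\end{theorem*}

Nothing is assumed about $p$, about the reduction or the field of definition of $X$, or about the growth or the coefficients of the map. There are only finitely many rational and elliptic curves on $X$ (\cite{OAI}; see \cite[Theorem 1.1]{GHX1}), so all entire curves lie in one proper algebraic subset.

A variety is \emph{groupless} if it receives no non-constant morphism from an abelian variety. Javanpeykar and Vezzani \cite[Conjecture 1.1]{JV} conjecture the following in all dimensions.

\begin{corollary*}[Corollary \ref{groupless}]
Let $X$ be a proper groupless variety of dimension at most two over $\C_p$. Every analytic map from a connected algebraic group to $X^\an$ is constant.
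\end{corollary*}

Both results follow from a theorem valid in any dimension. Let $f$ be a Zariski dense entire curve and let $v\in f^*\C_p(X)$ be non-constant. We call $f$ \emph{foliated} if the elements of $f^*\C_p(X)$ and all their derivatives with respect to $v$ generate a field of finite transcendence degree over $\C_p$. This holds if $f$ is tangent to a foliation by curves, and also if the coordinates of $f$ are differentially algebraic.

\begin{theorem*}[Degeneracy of foliated curves, Theorem \ref{main}]
A smooth projective variety of general type over $\C_p$ has no Zariski dense foliated entire curve.
\end{theorem*}

We do not treat non-foliated curves in dimension at least three.

The proof replaces ordinary jets by points with values in $B=B_{\mathrm{dR}}^+/\xi^{k+1}$. These jets are given coordinates by Teichm\"uller expansions, and the coordinates have Kummer monodromy. The monodromy yields a zero estimate which is false for ordinary jets. In exchange, $B$ is not continuously a $\C_p$-algebra, so a curve over $\C_p$ has no natural jets of this kind. We construct approximate ones with small denominators. This is the only place where the differential equation is used.

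The idea of using arithmetic jets comes from the Witt jets in OpenAI's work on Vojta's conjecture \cite{OAI}, which we know through the account in \cite[\S1.4]{GHX2}. No result of that work enters our proofs. The canonical class appears through an average over jet orders, as in Demailly \cite{Dem}. The zero estimate is modelled on Dyson's lemma and rests on Tate's normalized trace \cite{Tate}. The lifting estimates are in the spirit of Colmez \cite{Col} and Dwork--Robba \cite{DR}.

\subsection*{Outline of the paper}
Section \ref{sec:tame} introduces norms on $B$ and lifts algebraic numbers to $B$ with controlled denominators. Section \ref{sec:lift} lifts a foliated curve. Section \ref{sec:aux} constructs auxiliary functions on the jets of a variety of general type, and Section \ref{sec:zero} proves the zero estimate. Sections \ref{sec:lift}--\ref{sec:zero} are independent of one another and are combined in Section \ref{sec:proof}.

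\subsection*{Notations and conventions}
We write $K=\C_p$ and $|p|=1/p$. Logarithms are to base $p$, and vectors carry the maximum norm. The letter $C$ denotes constants which may change from line to line. Analytic spaces are Berkovich spaces; for subharmonic functions on curves see \cite{Thu}.

Let $X$ be smooth, connected and projective of dimension $n\ge1$. Embed it in a product of two projective spaces by complete very ample linear systems $|A|$ and $|A+K_X|$. Let $V\subseteq\A^N$ be the bicone over $X$, of dimension $\nu=n+2$. A point of $\A^N$ is written in blocks as $x=(\mathbf x_1,\mathbf x_2)$, and $(K^\times)^2$ acts by scaling the blocks. We fix bihomogeneous generators $F=(F_l)$ of the ideal of $V$, with coefficients in $\OO_K$.

\section{Tame lifts to the period ring}\label{sec:tame}

\subsection{Norms and digits}
Fix $k\geq1$. Let $\theta:\Ainf\to\OO_K$ be Fontaine's map, whose kernel is generated by $\xi=p-[p^\flat]$. Put $B=\Ainf[1/p]/\xi^{k+1}$ and $\Fil^j=\xi^jB$. For $a\in K$, the symbol $[a]$ denotes the Teichm\"uller lift of some compatible system of $p$-power roots of $a$.

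Let $\delta_0=0$ and $\delta_1>1$, and suppose $\delta_i+\delta_j\le\delta_{i+j}$. Every element of $B$ can be written as $\sum_{j\le k}[b_j]\xi^j$, and we give it the norm $\max_j|b_j|p^{-\delta_j}$. By induction on $j$, such a sum lies in the $\Ainf$-module generated by the $[c]\xi^j$ with $|c|\le rp^{\delta_j}$ exactly when this maximum is at most $r$. The norm is therefore well defined, ultrametric, submultiplicative and complete.

Unless stated otherwise we take $\delta_j=\delta j^2$ for an integer $\delta\ge2$. We write $\nm\cdot_\delta$ or $\nm\cdot$ for the norm and $\BB$ for its unit ball. With $u_j=\xi^j/[p^\flat]^{\delta j^2}$ we have $\nm{\sum[b_j]u_j}=\max|b_j|$, and we call the $b_j$ \emph{digits}. Note that
\begin{gather}
\nm b_{\delta+\delta'}\le p^{-\delta'}\nm b_\delta\quad(b\in\Fil^1),\label{rescale}\\
\nm{[a]+[b]-[a+b]}\le p^{-\delta}\max(|a|,|b|),\qquad \nm{u_iu_j}\le p^{-\delta}\quad(i,j\ge1).\label{carry}
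\end{gather}

\begin{definition}
A lift $\wt a\in B$ of $a\in K$ is \emph{$\delta$-tame} if $\nm{\wt a}_\delta\le|a|$. A family of lifts is \emph{$\delta$-coherent} if all their differences are $\delta$-tame.
\end{definition}

Products and inverses of tame lifts are tame. A finite coherent family extends to any further point $a$: take a nearest member $c$ and put $\wt a=\wt c+[a-c]$.

For a domain $R$, let $R^+$ be its integral closure in an algebraic closure of its fraction field. We use this when $R$ is an affinoid algebra, or is finitely generated over $K$ or $\overline\Q_p$. A \emph{point} of $R^+$ is an algebra homomorphism $q:R^+\to K$. Given a positive function $\Gamma$ on a set of points, put $R_\Gamma=\{r\in R^+:|r|\le\Gamma\}$. A \emph{$B$-function of type $\Gamma$} is a function on these points of the form $\sum\beta_i[r_i]$, where $\beta_i\to0$ in $B$ and each $r_i\in R_\Gamma$ comes with $p$-power roots in $R^+$. It is \emph{integral} if one can take $\beta_i\to0$ in $\Ainf$. When no type is mentioned, $\Gamma=1$.

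\begin{lemma}\label{digits}
Let $b$ be an integral $B$-function of type $\Gamma$ and let $e\ge1$. There is $G\in R_\Gamma$ such that, for any choice of its roots, $b=[G]+\xi b'+[p^\flat]^eb''$ with $b',b''$ integral of type $\Gamma$.
\end{lemma}
\begin{proof}
Consider the graded ring $S=\bigoplus_dR_{\Gamma^d}$, where $d\in\Z[1/p]_{\ge0}$. It has no $p$-torsion, and Frobenius induces a bijection $S/p^{1/p}\to S/p$. Hence $\theta:W(S^\flat)/\xi\to\widehat S$ is an isomorphism, as one checks modulo $p$. The same check applies in degree one: the elements $\sum p^i[r_i]$ with $r_i\in S^\flat$ of degree one form an $\Ainf$-module $W_1$, because Witt addition is homogeneous, and $W_1/\xi\cong\widehat{R_\Gamma}$. Since $W_1/(p,[p^\flat])=R_\Gamma/p$, the integral $B$-functions of type $\Gamma$ are the evaluations of elements of $W_1$. Now choose $G\equiv\theta(b)$ modulo $p^e$.
\end{proof}

By repeating this, we see that any $B$-function of type $\Gamma$ is within $p^{-e}\Gamma$ of a sum $\sum[a_j]u_j$ with $a_j\in R_\Gamma[1/p]$. Applying the maximum principle to the $a_j$ gives a \emph{maximum principle for $B$-functions} on a finite cover of an affinoid in $\A^1$: a bound which holds at all points above infinitely many residue classes of each boundary circle holds everywhere.

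Let $a_0,\dots,a_k$ be $N$-tuples of variables. Put $\mathcal R=K[a_0,\dots,a_k]^+$, fix roots of the variables, and set
\[x=a_0,\qquad \wt x=\textstyle\sum_j[a_j]u_j.\]
The points of $\mathcal R$ play the role of $k$-jets in $\A^N$.

\begin{lemma}\label{through}
Let $R$ be a $K$-algebra as above and let $b$ be an $N$-tuple of $B$-functions of type $\Gamma\ge1$ on $R^+$. Let $q_0$ and $q_*$ be points of $R^+$ and $\mathcal R$ with $b(q_0)=\wt x(q_*)$. For every $e$ there is a homomorphism $\phi:\mathcal R\to R^+$ with $q_0\phi=q_*$ and $\nm{\wt x(q\phi)-b(q)}\le p^{-e}\Gamma(q)$ for all $q$.
\end{lemma}
\begin{proof}
Choose approximate digits $\phi(a_j)$ of $b$ one at a time, with precision much higher than $e$. If the earlier digits and their roots take the prescribed values at $q_0$, then the next digit nearly does. Correct it by a small constant, and choose its roots to match at $q_0$. This defines $\phi$ on the normal domain $K[a^{1/p^\infty}]$. Extend it to $\mathcal R$. Two points of $\mathcal R$ that agree on a normal subring over which $\mathcal R$ is integral are Galois conjugate, so we can arrange $q_0\phi=q_*$.
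\end{proof}

\subsection{Lifting algebraic numbers}
Let $k_0$ be the maximal tamely ramified extension of $\Q_p$, and let $z=(z_1,\dots,z_r)\in K^r$ be algebraically independent over $k_0$. An element has \emph{complexity} at most $D$ if it is a root of a non-zero polynomial in $k_0[z][Y]$ of total degree at most $D$. By elimination, if boundedly many elements $\alpha_i$ have complexity at most $D$, then the roots of a non-zero polynomial of total degree at most $D$ in $z,\alpha_i,Y$ have complexity at most $D^C$. Here and below $D\ge2$, and $C$ may depend on $r$ and $k$.

Let $K_z$ be the algebraic closure of $k_0(z)$ in $K$. A \emph{section} is a $\Q_p$-algebra homomorphism $\iota:K_z\to B$ with $\theta\iota=\mathrm{id}$. By Hensel's lemma, sections correspond to lifts of $z$.

\begin{lemma}\label{step}
Let $\iota$ be a section that is $\delta$-tame on elements of complexity at most $D^C$. Let $H\in k_0[z,v,Y]$ be irreducible of degree at most $D$, involving $Y$ and not divisible by $Y$. Let $\Sigma_H\subset K_z$ consist of $0$ and the zeros in $v$ of the leading coefficient, the constant coefficient and the discriminant of $H$. Suppose that $H(v_0,\alpha_0)=0$ with $v_0\in K\setminus\Sigma_H$, and that $\wt v_0$ is $\delta$-coherent with $\iota(\Sigma_H)$. Then the root of $\iota(H)(\wt v_0,Y)$ above $\alpha_0$ is $(\delta+C\log D)$-tame.
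\end{lemma}
\begin{proof}
Let $c\in\Sigma_H$ be nearest to $v_0$. Choose $b\in k_0$ with $|pb|<|v_0-c|\le|b|$, and put
\[W=\{|v-c|\le|b|,\ \ |v-c'|\ge|pb|\text{ for all }c'\in\Sigma_H\}.\]
Then $H$ defines a finite \'etale cover of $W$, on which the root $\alpha$ is a unit. We work on its component through $(v_0,\alpha_0)$. Write $\wt v=\iota(c)+[v-c]+\beta$, where the constant $\beta\in\Fil^1$ has $\nm\beta\le|b|$ and is chosen so that $\wt v=\wt v_0$ at a point above $(v_0,\alpha_0)$. Newton's iteration terminates, so the lifted root $\wt\alpha$ is a $B$-function. By the maximum principle it suffices to bound $\wt\alpha/[\alpha]$ at the points $v=c'+b'\zeta$ of the boundary circles, where $b'\in\{b,pb\}$ and $\zeta$ runs through almost all roots of unity of order prime to $p$.

A derivation of norm at most $1$ on a henselian valued field containing $K$ has norm at most $D^2$ on an extension of degree at most $D$. Indeed, tame extensions cause no loss, and what remains is a tower of Kummer extensions of degree $p$. Each of these loses at most a factor $p$ in projecting to eigenspaces and a factor $p$ in differentiating a $p$-th root. Hence $|d^j\alpha/dv^j|\le|\alpha|(pD^2/|b|)^j$ for $j\le k$ and almost all $\zeta$.

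At such a point, $v-c$ and these derivatives have complexity at most $D^C$, so their images under $\iota$ are tame. In particular $\nm{\wt v-\iota(v)}\le|b|$. Taylor's formula gives
\[\wt\alpha=\iota(\alpha)+\sum_{j=1}^k\frac1{j!}\,\iota\Big(\frac{d^j\alpha}{dv^j}\Big)(\wt v-\iota(v))^j.\]
The sum lies in $\Fil^1$ and has norm at most $D^C|\alpha|$. We conclude by \eqref{rescale}.
\end{proof}

\begin{proposition}\label{goodsection}
For every $D$ there is a section that is $C\log D$-tame on all elements of complexity at most $D$.
\end{proposition}
\begin{proof}
Suppose $r=0$. Such an element lies in a finite extension $L/\Q_p$ whose ramification index has $p$-part at most $D$. The different of $L$ then has valuation at most $1+\log D$ \cite[III, \S6]{Ser}. Let $\varpi$ be a uniformizer, with Eisenstein polynomial $E$ over the maximal unramified subring. Since $E([\varpi])\in\xi\Ainf$, Hensel's lemma in $\BB$ shows that $\iota(\varpi)$ is tame once $\delta\ge2\log D+4$. Thus $\iota(\OO_L)\subseteq\BB$, and $\iota$ is tame on $L$.

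For the inductive step, take a section for $z_1,\dots,z_{r-1}$ that is tame up to a sufficiently high power of $D$. The lifts of the set $\Sigma$ of elements of complexity at most $2D^2$ are then coherent. If $z_r$ lies in the closure of $\Sigma$, lift it by continuity. Otherwise put $\wt z_r=\iota(c)+[z_r-c]$, where $c\in\Sigma$ realizes the distance to $z_r$ up to a factor $p$. After increasing $\delta$ by one, $\wt z_r$ is coherent with $\iota(\Sigma)$. Now apply Lemma \ref{step} with $v_0=z_r$.
\end{proof}

\section{Lifting an entire curve}\label{sec:lift}

Let $f:\Gm\to X^\an$ be Zariski dense and foliated. Let $t$ be the coordinate on $\Gm$, and put $s=\log|t|$ and $\mathcal A_L=\{|s|\le L\}$. On $\mathcal A_L$ we write $f=(\mathbf f_1,\mathbf f_2)$, where the entries of each block have no common zero. The Laplacian $\mu_i$ of $\log\nm{\mathbf f_i}$ is a positive, locally finite, integer-valued measure on points of type 2. Fix an open residue disc $\Delta$ of the unit circle that carries no mass of $\mu=\mu_1+\mu_2$. Given a section $\iota$, we write $\wt F=\iota(F)$.

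\begin{proposition}\label{lift}
Fix $k$ and a finite set $\mathcal S\subset K$ containing the coefficients of $F$. There is a sequence of data $(\tau,\delta,\lambda,L,\iota,\wt g,\chi)$ with $\tau\to\infty$, $\delta\to\infty$, $\delta=o(\tau)$ and $\tau=o(\lambda)$, having the following properties. The section $\iota$ is $\delta$-tame on $\mathcal S$, and $\wt g$ is an $N$-tuple of $B$-functions on $\OO(\mathcal A_L)^+$ whose reduction $g=\theta(\wt g)$ has entries in $\OO(\mathcal A_L)^+$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item $\nm{\wt g}\le1$ and $\nm{\wt F(\wt g)}\le p^{-4\lambda}$ everywhere.
\item The function $\psi=\log\nm{\mathbf g_1}+\log\nm{\mathbf g_2}$ descends to $\mathcal A_L$. It vanishes at the two boundary points and equals $-\tau$ on $\Delta$.
\item Let $y\in V$ lie over $f(t)$ with $t\in\Delta$, and let its blocks have norm $1$. At any point above $t$ we have $\wt g=[c]\cdot\wt y$, where $c\in(K^\times)^2$, $\nm{\wt y}\le1$ and $\nm{\theta(\wt y)-y}\le p^{-\lambda}$.
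\item The function $\chi\le0$ is continuous and subharmonic on $\mathcal A_L$. It is $o(\tau)$ on $\Delta$, and $\chi\le\max(\psi,-\lambda)+o(\lambda)$ uniformly.
\end{enumerate}
\end{proposition}

Here $\tau$ is a truncated Nevanlinna characteristic. The essential point is that $\delta=o(\tau)$.

\subsection{Lifting one function}
Let $\Omega$ be an annulus $\mathcal A_L$ with finitely many open discs removed. Mark a point $t_j$ in each hole, taking $t_0=0$ in the central one, and choose coherent lifts $\wt t_j$. We call a lift $\wt t$ \emph{coherent} if it is coherent with this marking.

Let $W\subseteq\Omega$ be a connected affinoid having at least one hole, each of its holes containing a marked point. The Mittag-Leffler decomposition gives an orthonormal basis of $\OO(W)$ made of powers of functions $(t-t_j)/r$ and $r_j/(t-t_j)$. Replace these by $(t-\wt t_j)/[r]$ and $[r_j]/(t-\wt t_j)$. The series in the resulting functions with coefficients tending to zero in $B$ form a ring $B(W)$. It does not depend on the marking, and its graded pieces for $\Fil$ are copies of $\OO(W)$. Let $\BB(W)$ consist of the series with coefficients in $\BB$.

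\begin{lemma}\label{cauchy}
If $h\in\BB(W)+\Fil^j$, then $h(\wt t)\in\BB+\Fil^j$ for every coherent $\wt t$. The converse holds even if the values are tested at just one coherent lift of each point of $W(K)$.
\end{lemma}
\begin{proof}
The first claim is clear. For the converse, suppose $h\in\Fil^i$ with $i<j$. Then $\theta(h/u_i)$ is bounded by $1$, so it lifts to $\BB(W)$. Subtract $u_i$ times this lift and continue.
\end{proof}

A \emph{subdivision} of $\Omega$ is a finite cover by affinoids $W_\alpha$, the inverse images of closed subtrees of the skeleton, such that two pieces meet in a closed annulus or not at all, and no three meet. Additive Cousin problems on a subdivision are solved as follows. Split the function on each overlap into its Laurent parts $h^++h^-$. Use $h^+$ on the pieces inside the overlap and $-h^-$ on those outside, and sum over the overlaps. This does not increase norms, either over $K$ or over $B$.

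\begin{lemma}\label{hurwitz}
Let $\Sigma\subset K$ be finite, with $\delta$-coherent lifts. Let $v\in\OO(\Omega)$ omit $\Sigma$ and have nowhere vanishing derivative $v'$. Suppose that for every $c\in K$ the slopes of $\log|v-c|$ along the skeleton are bounded by $D$ in absolute value. Then, for $\delta'=\delta+C\log D$, there are a $\delta'$-coherent marking with $\wt t_0=0$ and a lift $\wt v\in B(\Omega)$ with the following property. Every $t\in\Omega(K)$ has a $\delta'$-coherent lift $\wt t$ for which $\wt v(\wt t)$ is $\delta'$-coherent with the lifts of $\Sigma$.
\end{lemma}
\begin{proof}
For $\zeta$ in the skeleton, let $r(\zeta)$ be its radius and put $\rho(\zeta)=\min_c|v-c|_\zeta$. Looking at the dominant non-constant Laurent term on an edge gives $r|v'|\ge\rho/D$. Take a subdivision so fine that the two radii of each overlap have ratio at most $p$, and that there are $c_\alpha\in K$ and $\rho_\alpha\in K^\times$ with
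\[|v-c_\alpha|\le|\rho_\alpha|\ \text{ on }W_\alpha,\qquad |\rho_\alpha|\le p^2\rho\ \text{ on its skeleton}.\]
Extend the lifts of $\Sigma$ coherently to the $c_\alpha$. We shall arrange, by induction on $j$, that
\begin{equation}\label{hur}
\wt v-\wt c_\alpha\in[\rho_\alpha]\BB(W_\alpha)+\Fil^j\quad\text{for all }\alpha,
\end{equation}
increasing $\delta$ by $C\log D$ at each step. For $j=1$ any lift works. The case $j=k+1$ proves the lemma. Indeed, for $c\in\Sigma$ the function $v-c$ is a unit, so $|\rho_\alpha|\le p^2|v-c|$ on $W_\alpha$. Then $\nm{\wt v(\wt t)-\wt c}\le p^2|v(t)-c|$, and \eqref{rescale} removes the factor $p^2$. A translation makes $\wt t_0=0$.

Assume \eqref{hur}, and write $\wt v-\wt c_\alpha\equiv\varphi_\alpha+u_je_\alpha$ modulo $\Fil^{j+1}$, with $\varphi_\alpha\in[\rho_\alpha]\BB(W_\alpha)$ and $e_\alpha\in\OO(W_\alpha)$. On an overlap of outer radius $r$ we have $|(e_\alpha-e_\beta)/v'|\le CDr$. Solve the Cousin problem $\kappa_\alpha-\kappa_\beta=(e_\alpha-e_\beta)/v'$ as above. If $d$ denotes distance to the marked set, then
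\[|\kappa_\alpha(t)-\kappa_\beta(t')|\le CD\max(|t-t'|,d(t),d(t')).\]
It suffices to check this for the contribution of one overlap. Each Laurent part is $CD$-Lipschitz on its own side. If $t$ and $t'$ are on different sides, both values are at most $CDr$, while the maximum is at least $r/p$.

Let $\kappa^{(i)}$ be the value of some $\kappa_\alpha$ at a point on the boundary circle of the $i$-th hole. Then $|\kappa_\alpha(t)-\kappa^{(i)}|\le CD|t-t_i|$ and $|\kappa^{(i)}-\kappa^{(l)}|\le CD|t_i-t_l|$. Choose coherent lifts of the $\kappa^{(i)}$ and replace $\wt t_i$ by $\wt t_i-u_j\wt\kappa^{(i)}$. Keeping the element $u_j$ fixed, increase $\delta$ until $CD\nm{u_j}\le1$. The new marking is coherent. If $\wt t$ is coherent for it, then $\wt t+u_j\kappa_\alpha(t)$ is coherent for the old marking modulo $\Fil^{j+1}$.

The functions $e_\alpha-v'\kappa_\alpha$ glue to some $e\in\OO(\Omega)$. Replace $\wt v$ by $\wt v-u_j\wt e$. Then $\wt v(\wt t)-\wt c_\alpha\equiv\varphi_\alpha(\wt t+u_j\kappa_\alpha(t))$ modulo $\Fil^{j+1}$, and Lemma \ref{cauchy} gives \eqref{hur} for $j+1$.
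\end{proof}

\subsection{Proof of Proposition \ref{lift}}

The \emph{depth} of a point of $\Gm$ is its distance $\log(|t|/r)$ from the skeleton, where $r$ is its radius. A \emph{hole of depth $\ell$} is an open disc $\{|t-t_j|<p^{-\ell}|t_j|\}$.

\medskip\noindent\emph{Step 1: Choice of scales.} Put
\[\tau(L,\ell)=\tfrac12\int_{\mathrm{depth}\le\ell}\max(L-|s|,0)\,d\mu,\]
and let $T(L)$ be the largest integer $T$ with $\tau(L,p^{\sqrt T})\ge T$. This is finite and non-decreasing in $L$. Since $\mu\neq0$, it is at least $L/C$ for large $L$. There are arbitrarily large rational $L$ with $T(L+1/T(L))\le2T(L)$, since otherwise iteration would make $T$ unbounded on a bounded interval. Our sequence runs through these $L$.

Put $T=T(L)$, $L^*=L+1/T$ and $\ell=\lfloor p^{10\sqrt T}\rfloor$. Then $\tau(L^*,\ell)<100T$, so the mass of $\mu$ at depth at most $\ell$ in $\mathcal A_L$ is $O(T^2)$. The interval $[p^{\sqrt T},p^{2\sqrt T}]$ contains an unbounded number of disjoint intervals $[\lambda/T^3,4\lambda]$. We can therefore choose an integer $\lambda$, with this interval inside the larger one, such that
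\begin{equation}\label{window}
\tau(L,4\lambda)-\tau(L,\lambda/T^3)=o(T).
\end{equation}
Set $\tau=\tau(L,4\lambda)$. Then $T\le\tau\le100T$, $\log\lambda=O(\sqrt T)$, $T=\lambda^{o(1)}$ and $\ell\ge\lambda^5$.

\medskip\noindent\emph{Step 2: Truncation.} Divide $\mathbf f_i$ by a polynomial that has, in each hole of depth $\ell$ in $\mathcal A_{L^*}$, as many zeros as the $\mu_i$-mass of that hole. We call the result $h^*$ the \emph{truncation} of $f$ at $(L^*,\ell)$. Outside these finitely many holes,
\[\log\nm{\mathbf h_i^*}=\sigma_i^*(s)+\psi_i^*,\]
where $\sigma_i^*$ is affine and $\psi_i^*\le0$ is the Green potential on $\mathcal A_{L^*}$ of the part of $\mu_i$ of depth at most $\ell$.

Suppose a function is analytic outside finitely many holes of depth $\ell$ and is bounded by $p^{\sigma(s)}$, with $\sigma$ affine. After multiplying by a power of $t$ we may assume that $\sigma$ has slope in $[-1,0]$. The polar part at the hole around $t_j$ is bounded by $p^{\sigma(\log|t_j|)-\ell}|t_j|/|t-t_j|$. Hence
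\begin{equation}\label{polar}
\text{at depth $e\le\ell$, all polar parts are bounded by }p^{\sigma(s)-\ell+e}.
\end{equation}
We also need a Harnack inequality. If $u\le0$ is subharmonic on $\mathcal A_{L^*}$ and $\zeta,\zeta'\in\mathcal A_L$, then the slopes of $u$ on $\mathcal A_L$ are at most $T^C|u(\zeta')|$ in absolute value, and $|u(\zeta)|\le T^C(1+\mathrm{depth}\,\zeta)|u(\zeta')|$. Indeed, $u$ is convex along the skeleton and decreases away from it, and its slopes off the skeleton are bounded by the total change of slope along it.

Fix a closed disc in $\Delta$, with Gauss point $\zeta_1$. Let $H$ be bihomogeneous of degree $O(d)$, with coefficients in $\OO_K$, where $1\le d\le\lambda^2$. Write $|H|$ for the value of $|H(f)|$ after normalizing both blocks of $f$. We claim that the following hold at points of $\mathcal A_L$ of depth at most $4\lambda$.
\begin{enumerate}[label=(\alph*)]
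\item If $\log|H|(\zeta_1)\ge-Cd$, then $\log|H|\ge-d\lambda T^C$ and its slopes are $O(dT^C)$.
\item If $d=\lambda^2$ and $\log|H|(\zeta_1)\le-d^2/2$, then $\log|H|\le-d^2/T^C$.
\end{enumerate}
To see this, remove the polar parts from $H(h^*)$, take $\log|\cdot|$ and subtract the affine bound. We obtain a subharmonic $u\le0$ on $\mathcal A_{L^*}$. By \eqref{polar}, at depth at most $4\lambda$ it agrees with $\log|H|+\sum_i(\deg_iH)\psi^*_i$, unless both are at most $-\ell/2$. Since $\psi_i^*(\zeta_1)=O(T)$ and $\psi_i^*=O(\lambda T^C)$ at this depth, both claims follow from the Harnack inequality.

\medskip\noindent\emph{Step 3: Algebraic approximation.} Divide each block of $f$ by its first entry. Let $v$ be one of the resulting non-constant ratios, and let $y$ denote any of the others. Since $f$ is foliated, the ratios and their $v$-derivatives generate a finitely generated field. After adjoining the inverse of a common denominator, the ratios are thus among the components of a solution $w$ of a polynomial system $dw/dv=R(w)$. Choose $t_*\in\Delta$ where $w$ is regular and $v'\ne0$. The $j$-th Taylor coefficient of $y$ in $v-v(t_*)$ is a polynomial over $\Q$, of degree $O(j)$, in $w(t_*)$ and the coefficients of $R$. Let $z$ be a transcendence basis over $k_0$ for these numbers together with $\mathcal S$.

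Put $d=\lambda^2$. By Cramer's rule there is a non-zero $P_y(v,Y)$, of degree at most $d$ in each variable, such that $P_y(v,y)$ vanishes to order $d^2$ at $t_*$. Its coefficients are polynomials of degree at most $d^C$ in our fixed numbers. Its roots are therefore algebraic functions of complexity at most $d^C$ over $k_0(z,v)$. Scale $P_y$ to have Gauss norm $1$, and let $c_y(v)$ be a coefficient of a power of $Y$ that has Gauss norm $1$.

Consider the roots of the $P_y$, their differences, and the values of the dehomogenized $F_l$ at $v$ and any choice of roots. These are finitely many algebraic functions of complexity at most $d^C$. Let $\Sigma$ be the union of the sets $\Sigma_H$ of Lemma \ref{step} for the non-zero ones. By Proposition \ref{goodsection} there is a section $\iota$, tame on $\mathcal S$, to which that lemma applies with $\delta=O(\log\lambda)$. We shall enlarge $\delta$ a bounded number of times by $O(\log\lambda)$, so that in the end $\delta\asymp\log\lambda=o(\tau)$.

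Remove finitely many holes of depth $4\lambda$ from $\mathcal A_L$ to obtain an affinoid $\Omega$. We choose the holes to contain $v^{-1}(\Sigma)$, the mass of $\mu$ of depth greater than $4\lambda$, and the zeros of $v'$, of the $c_y(v)$ and of the entries of $f$. Apply (a) and (b), with $\zeta_1$ the Gauss point of a small disc around $t_*$. On $\Omega$ we obtain
\[\big|\log|v|\big|,\ \big|\log|y|\big|\le\lambda T^C,\qquad \log|c_y(v)|\ge-d\lambda T^C,\qquad \log|P_y(v,y)|\le-d^2/T^C.\]
The Gauss norm of $P_y(v,\cdot)$ is at least $|c_y(v)|$. Factoring this polynomial shows that at each point of $\Omega$ one of its roots is within $\varrho:=p^{-\lfloor\lambda^{3/2}\rfloor}$ of $y$.

\medskip\noindent\emph{Step 4: Lifting the ratios.} At $\zeta\in\Omega$, the distinct roots within $\varrho$ of $y$ form a Galois stable set. They define a monic factor of the squarefree part of $P_y$ on a neighbourhood of $\zeta$, on which they stay within $p\varrho$ of $y$. After removing finitely many more holes of depth $4\lambda$, we may assume that such factors exist on all pieces $W_\alpha$ of a subdivision.

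By (a), applied to linear forms, the slopes of $\log|v-c|$ are at most $T^C$, uniformly in $c$. Lemma \ref{hurwitz} gives a marking, a lift $\wt v$, and a lift $\wt t$ of each $t\in\Omega(K)$. All the following estimates are made at these $\wt t$, which suffices by Lemma \ref{cauchy}.

Lift the factors to $B(W_\alpha)$ by Hensel's lemma, using $\iota$ and $\wt v$. Let $\wt y_\alpha\in B(W_\alpha)$ be the mean of the roots of the lifted factor. By Lemma \ref{step}, the lifted roots and their differences are tame. Hence $\wt y_\alpha$ is within $pd\varrho$ of the lift of any root that is within $p\varrho$ of $y$. Solving a Cousin problem, we get $\wt y\in B(\Omega)$ with the same property. After a correction of norm at most $pd\varrho$, it lifts $y$. Since $|y|\ge p^{-\lambda T^C}$, its values are tame. The values of the $F_l$ at the nearby roots are at most $\varrho p^{\lambda T^C}$, and their lifts are tame. So the dehomogenized $\wt F_l$ have norm at most $\varrho p^{\lambda T^C}\le p^{-4\lambda}$ at the lifted ratios.

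\medskip\noindent\emph{Step 5: Filling the holes.} Let $h$ be the truncation of $f$ at $(L,4\lambda)$, so that $\log\nm{\mathbf h_i}=\sigma_i+\psi_i$ on $\Omega$. We may assume that the slope of $\sigma_i$ lies in $[-1,0]$. The first entry of each block is a unit on $\Omega$. It is therefore the product of a constant, powers of the $t-t_j$, and a function congruent to $1$, and so has a lift with tame values. Multiplying by the lifted ratios gives a lift $\wt h\in B(\Omega)^N$ with tame values.

Subtract from $\wt h$ its polar parts at the holes of depth $4\lambda$. This leaves a Laurent series over $B$. By Lemma \ref{cauchy}, applied on the boundary circle of each hole, \eqref{polar} holds over $B$ with $\ell=4\lambda$. Thus at almost all residue classes of a circle $|t|=p^s$, the Laurent series differs from $\wt h$ by at most $p^{\sigma_i(s)-4\lambda}$ in the $i$-th block. Evaluate it at $[t]$. Then divide the $i$-th block by $[c_it^{e_i}]$, where $c_i\in K^\times$ and $e_i\in\Q$ satisfy $\log|c_it^{e_i}|=\sigma_i$. This defines $\wt g$.

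Cauchy's inequalities on the two boundary circles give (i). We have $\psi_1+\psi_2=-\tau$ on $\Delta$, and $h$ has no pole in $\Delta$. Together with Cauchy's inequality on the unit circle, this gives (ii) and (iii).

Let $\chi$ be the Green potential on $\mathcal A_L$ of the part of $\mu$ with depth in $(\lambda/T^3,4\lambda]$. It is $o(\tau)$ on $\Delta$ by \eqref{window}. The potential of the shallower part is $O(T+T^2\lambda/T^3)=o(\lambda)$ everywhere, so $\chi\le\psi_1+\psi_2+o(\lambda)$. By \eqref{polar}, $\max(\psi,-\lambda)=\max(\psi_1+\psi_2,-\lambda)$ at depth at most $2\lambda$. On a hole of depth $2\lambda$, the tuple $g$ varies by at most $p^{-2\lambda}$ and $\chi$ is at most its boundary value. This proves (iv). \qed

\section{The auxiliary functions}\label{sec:aux}

In this section $X$ is of general type. We fix a finite set $\mathcal S$ containing the coefficients of $F$ and of the finitely many polynomial identities on $V$ used below. We assume that $\iota$ is $(\delta/2)$-tame on $\mathcal S$, so that $\nm{\iota(c)-[c]}\le p^{-\delta/2}|c|$ for $c\in\mathcal S$. Let $\wt V(B)$ be the set of zeros of $\wt F$ in $B^N$.

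Let $\mathcal U_\lambda$ be the set of points $q$ of $\mathcal R$ such that both blocks of $x(q)$ have norm $1$ and $\wt x(q)$ is within $p^{-\lambda}$ of $\wt V(B)\cap\BB^N$. An element integral over a polynomial ring has \emph{degree at most $D$} if it satisfies a monic equation whose $i$-th coefficient has degree at most $iD$. Equivalently, it grows at most like the $D$-th power of the variables.

\begin{proposition}\label{aux}
There are an integer $k$, constants $C$ and $0<\gamma'<\gamma$, a bidegree $\mathbf d\in\Q^2$ with $\OO(\mathbf d)|_X$ big, and a positive bidegree whose monomials we denote by $x^\alpha$, with the following property. For all large $\delta$ and $\lambda$ and all $\iota$ as above, there are $m\ge1$ and $S_\alpha\in\mathcal R$ of degree at most $Cm$ such that:
\begin{enumerate}[label=(\roman*)]
\item $S_\alpha/x^{m\alpha}$ has bidegree $-m\mathbf d$ under simultaneous scaling of the blocks of all $a_j$.
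\item If $\nm{\wt x}\le1$, then $|S_\alpha|\le p^{Cm}$. If also $\nm{\wt F(\wt x)}\le p^{-\lambda}$, then
\[|x^{m\beta}S_\alpha-x^{m\alpha}S_\beta|\le p^{(C-\gamma\lambda)m}.\]
\item The number $\MM=\sup_{\mathcal U_\lambda}\max_\alpha\log|S_\alpha|$ is at least $-(C+\gamma'\lambda)m$.
\end{enumerate}
\end{proposition}

Thus the $S_\alpha/x^{m\alpha}$ nearly glue to a non-zero function on jets of $X$ with a negative twist. We shall need a uniform Hensel lemma. It holds for any of the norms of Section \ref{sec:tame} with $\delta_j\ge\delta j^2$.

\begin{lemma}\label{newton}
There is a constant $c_0$ with the following property. If $x=\theta(\wt x)$ has blocks of norm $1$, $\nm{\wt x-[x]}\le p^{-c_0}$ and $\nm{\wt F(\wt x)}\le p^{-2c_0}$, then $\wt x$ is within $p^{c_0}\nm{\wt F(\wt x)}$ of $\wt V(B)$. Moreover, if such an $x$ lies in $V$, then $\mathrm{dist}(a,\ker dF_x)\le p^{c_0}\nm{dF_xa}$ for all $a\in K^N$.
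\end{lemma}
\begin{proof}
The part of $V$ where both blocks are non-zero is smooth. It is covered by finitely many open sets $\{h\ne0\}$ on which $N-\nu$ of the $F_l$ generate the ideal and have an invertible Jacobian minor. By the Nullstellensatz, one $|h(x)|$ is bounded below when $F(x)$ is small. Apply Hensel's lemma in the unit ball of $B$ to the corresponding equations. The remaining equations hold at the solution because $\iota$ is a homomorphism. The last claim follows by inverting the same minor.
\end{proof}

\begin{proof}[Proof of Proposition \ref{aux}]
\emph{Step 1: Models.} The differential $dF$ is a map of vector bundles on $X$ between sums of line bundles $\OO(a,b)$, and it has constant rank. Its kernel $\mathcal T$ is an extension of $T_X$ by $\OO^2$. So $\mathcal T$ has rank $\nu$, and $\det\mathcal T^\vee=K_X=\OO(-1,1)|_X$. Let $\mathcal N$ be the image of $dF$.

Choose an admissible blow-up $\mathcal P$ of the product of projective spaces over $\OO_K$, such that $\mathcal T$ and $\mathcal N$ extend to subbundles of these sums on the closure $\mathcal X$ of $X$. Then $\det\mathcal T^\vee$ differs from $\OO(-1,1)$ by a vertical Cartier divisor, which we may take to be effective. After blowing up the corresponding subscheme of $\mathcal P$, the bundle $\det\mathcal T^\vee$ is the restriction of a line bundle $\mathcal K$ on $\mathcal P$. Fix an ample $\mathcal H$ on $\mathcal P$ and a rational $\epsilon_0>0$ such that $\mathcal L=\mathcal K-\epsilon_0\mathcal H$ is big on $X$. Put
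\[H_k=\sum_{j=1}^k\frac1j,\qquad \mu_k=\frac{H_k}{\nu k+1},\]
and let $\mathbf d$ be the bidegree of $\mu_k\mathcal L$. The integer $k$ is chosen in Step 3.

Compactify the variables $a_1,\dots,a_k$ to a weighted projective bundle over $\mathcal P$, giving $a_j$ weight $j$ and adding one variable of weight $1$. At a point where both blocks of $x$ have norm $1$, the model metric on $\OO(1)$ is given by
\[w=\max(1,\nm{a_1},\nm{a_2}^{1/2},\dots,\nm{a_k}^{1/k}).\]
Let $\nm\cdot_w$ be the norm on $B$ with $\delta_j=\delta j^2+j\log w$, so that $\nm{\wt x}_w\le1$. Let $\nm\cdot'$ be obtained from it by adding the integer $c_1=\lceil c_0\rceil+1$ to $\delta_1,\dots,\delta_k$. Fix an integer $c>2c_1$ so large that points within $p^{c_0-c}$ of each other have the same reduction in $\mathcal P$.

Expanding gives $\wt F_l(\wt x)=\sum b_ju_j$, where $b_j$ is an integral $B$-function whose type is $w^j$, extended with the bidegree of $F_l$. Apply Lemma \ref{digits} repeatedly over $\overline\Q_p$. We obtain tuples $G_j=(G_{j,l})$ of algebraic functions of these types with
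\[\nm{\wt F(\wt x)-\textstyle\sum[G_j]u_j}_w<p^{-\lambda-c}.\]
Their bounds force them to be bihomogeneous. So they are sections of $\OO(j)\otimes\OO(\deg F_l)$ on a finite normal cover $Y$ of the weighted projective bundle. We take $Y$ over the ring of integers of a finite extension of $\Q_p$, and so large that $\OO(1)$ is invertible on it.

Let $\mathcal J$ be the ideal generated by $p^{\lambda+c}$, $G_0$ and the $p^{c_1}G_j$ for $j\ge1$. Its absolute value at a $K$-point is
\[J=\max(p^{-\lambda-c},\nm{\wt F(\wt x)}').\]
Let $Y'$ be the normalized blow-up of $\mathcal J\cdot(\mathcal J,p^c)$. On it, write $(\mathcal J,p^c)=\OO(-E_0)$ and $\mathcal J=\OO(-E_0-E)$. The effective Cartier divisor $E$ lies in the special fibre, and its local equation has absolute value $\min(1,p^cJ)$. It is non-empty by Lemma \ref{newton}, and $E_0=\mathrm{div}(p^c)$ near it.

\medskip\noindent\emph{Step 2: The structure of $E$.} Define a bundle of toric varieties $\Pi$ over the special fibre $\mathcal X_s$ in two stages. First take the weighted projective compactification of $\{(a_1,\dots,a_k)\in\mathcal T^k\}$. Then take over it the projective compactification of $\bigoplus_{j=0}^k\mathcal N\otimes\OO(j)$. We have $\dim\Pi=N(k+1)-2=\dim E$. For $m$ and $t$ divisible by $k!$ there are line bundles $\OO(m,t)$ on $\Pi$. If $m>kt\ge0$, then $\OO(m,t)$ is nef on the fibres and has no higher direct images on $\mathcal X_s$. Its direct image is
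\begin{equation}\label{direct}
\bigoplus\ \bigotimes_{j=1}^k\mathrm{Sym}^{l_j}\mathcal T^\vee\otimes\bigotimes_{j=0}^k\mathrm{Sym}^{n_j}\mathcal N^\vee,\qquad \sum j(l_j+n_j)\le m,\quad\sum n_j\le t.
\end{equation}

\emph{Claim.} The $a_j$ and the generators of $\mathcal J$ define a finite morphism $E_{\mathrm{red}}\to\Pi$, under which $\OO(m,t)$ pulls back to $\OO(m)(-tE)$.

These sections define a morphism to the analogous bundle over $\mathcal P$ formed with the ambient sums of line bundles. It is finite, because $E$ is finite over the blow-up of $\mathcal J$. It remains to see that the image lies in $\Pi$. A closed point of $E$ is the reduction of a $K$-point with $J<p^{-c}$ and $w<\infty$. By Lemma \ref{newton} we have $\wt x=\wt x_0+b$ there, with $\wt x_0\in\wt V(B)$ and $\nm b'\le p^{c_0}J$. Put $x_0=\theta(\wt x_0)\in V$. It has the same reduction in $\mathcal P$ as $x$.

By \eqref{carry}, the equation $\wt F(\wt x_0)=0$ shows that $dF_{x_0}$ sends the $j$-th digit of $\wt x_0$ to a vector of norm at most $p^{-\delta/2}w^j$. Also $\nm b_w<1$. So $a_j$ is at distance less than $w^j$ from $\mathcal T_{x_0}$.

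Next, $\nm{\wt x_0-[x_0]}'\le p^{-c_1}$. If $b_j$ are digits of $b$, Taylor's formula gives
\[\nm{\wt F(\wt x)-\textstyle\sum[dF_{x_0}b_j]u_j}'\le\max(p^{-c_1},\nm b')\,\nm b'<J.\]
So the tuples $G_0$ and $p^{c_1}G_j$, normalized by $Jw^j$, reduce into $\mathcal N$. This proves the claim.

\medskip\noindent\emph{Step 3: Cohomology on $\Pi$.} Let $X_1$ be a projective birational model of a component of $\mathcal X_s$, on which $\mathcal T^\vee$ and $\mathcal N^\vee$ have filtrations by line bundles. Let $\mathcal T_1,\dots,\mathcal T_\nu$ be the graded pieces of $\mathcal T^\vee$; their sum is $\mathcal K$. Suppose $t\le\gamma m$ with $\gamma<1/2k$. After twisting by $-m\mu_k\mathcal L$, the bundle \eqref{direct} is filtered by line bundles indexed by monomials:
\[m\mu_k\epsilon_0\mathcal H+\sum_i(r_i-m\mu_k)\mathcal T_i+(\text{at most $\gamma m$ graded pieces of }\mathcal N^\vee).\]
Here $r_i=\sum_jl_{j,i}$, where $l_{j,i}$ is the exponent of $\mathcal T_i$ in the $j$-th factor.

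In a lattice of line bundles, restriction sequences show that $h^i$ changes by $O(R^{n-1})$ between neighbouring elements of size at most $R$. Also $\mathcal H$ is nef and big on $X_1$. Put $\beta=\sum_i|r_i/m\mu_k-1|+\gamma/\mu_k$. For the line bundle above we get
\[\big|h^0-v_1(m\mu_k)^n\big|+h^1\le(m\mu_k)^n\big(C\beta(1+\beta)^{n-1}+o(1)\big)\quad(m\to\infty),\]
where $v_1>0$ and $C$ do not depend on $k$.

Fix the exponents of the pieces of $\mathcal N^\vee$. The $l_{j,i}$ then range over $\sum jl_{j,i}\le m'$, for some $m'\in[(1-k\gamma)m,m]$. As $m\to\infty$, the numbers $jl_{j,i}/m'$ become uniformly distributed on the standard simplex of dimension $\nu k$. Its coordinates have mean $1/(\nu k+1)$, negative covariances, and $e$-th moments at most $e!/(\nu k+1)^e$. Therefore $r_i/m'\mu_k$ has mean $1$, variance at most $2/H_k^2$, and $e$-th moments at most $e!$. By Cauchy--Schwarz, the mean of $\beta(1+\beta)^{n-1}$ is as small as we wish, if we choose $k$ large and then the rational number $\gamma$ small.

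Let $\mathrm{rk}(m,t)$ be the rank of \eqref{direct}. We conclude that on the pull-back of $\Pi$ to each $X_1$, the bundle $\OO(m,t)-m\mu_k\mathcal L$ satisfies
\begin{equation}\label{morse}
\big|h^0-v\,m^n\,\mathrm{rk}(m,t)\big|\le\tfrac1{10}v\,m^n\,\mathrm{rk}(m,t),\qquad h^1\le\tfrac1{10}v\,m^n\,\mathrm{rk}(m,t),
\end{equation}
with $v=v_1\mu_k^n$, for large divisible $m$ and all $t\le\gamma m$ divisible by $k!$. This fixes $k$ and $\gamma$. Since $\mathrm{rk}(m,t)\asymp m^{\nu k}(1+t)^{(N-\nu)(k+1)}$, we can fix a rational $\gamma'<\gamma$ such that the terms with $t\ge\gamma'm$ contribute at most half of $\sum_{t<\gamma m}\mathrm{rk}(m,t)$. None of these choices depends on $Y$.

\medskip\noindent\emph{Step 4: A section on a thickening of $E$.} Put $\mathcal M=\OO(1)-\mu_k\mathcal L$. Filter $m\mathcal M|_{\gamma mE}$ by the sheaves $(m\mathcal M-tE)|_{k!E}$, where $t<\gamma m$ is divisible by $k!$.

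On an integral projective variety, the cohomology of a coherent sheaf twisted by line bundles of size $O(m)$ is, to leading order, its generic rank times that of the line bundles. It is also birationally invariant to leading order. We apply this to the direct images on $\Pi$ of the graded pieces of $\OO_{k!E}$ for its nilradical. By the Claim, the lengths of $H^0$ and $H^1$ of $(m\mathcal M-tE)|_{k!E}$ satisfy \eqref{morse} for some $v>0$, up to $O(m^{\dim E-1})$.

Let $I=vm^n\sum_{t<\gamma m}\mathrm{rk}(m,t)$, which has order $m^{\dim E+1}$. Then $H^0(\gamma mE,m\mathcal M)$ has length at least $(0.8-o(1))I$. The kernel of restriction to $\gamma'mE$ has length at most $(0.55+o(1))I$. So for large divisible $m$ there is a section $P$ on $\gamma mE$ whose restriction to $\gamma'mE$ is non-zero.

Since $Y'$ is normal, this restriction is non-zero at the generic point of a component of $E$. That component dominates a component of $\Pi$. So $w=1$ and $J=p^{-\lambda-c}$ at any $K$-point $q$ reducing to a general point of it. At such a point, Step 2 gives $q\in\mathcal U_\lambda$, and local lifts of $P$ satisfy $|P(q)|\ge p^{-\gamma'\lambda m}$ in the model metric.

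\medskip\noindent\emph{Step 5: Extension to $Y'$.} The class $\mathcal E=\OO(1)+\OO(1,1)$ on $Y$ is nef and ample over $\mathcal P$. If $e$ bounds the degrees of the $F_l$, the generators of $\mathcal J$ show that $2k\mathcal E+\OO(2e,2e)-(E+2E_0)$ is nef on $Y'$. It is also ample over $Y$. As $2k\gamma<1$, the class $\mathcal M+d_0\mathcal H-\gamma(E+2E_0)$ is ample for a large $d_0$ independent of $Y$.

Let $x^\alpha$ run through the monomials of the bidegree of $d_0\mathcal H$. There is a constant $c_2$, independent of $Y$, such that $p^{c_2m}x^{m\alpha}P$ is a well-defined section of $m(\mathcal M+d_0\mathcal H)$ on $\gamma m(E+2E_0)$. By Serre vanishing, for large $m$ it extends to a section $S_\alpha$ on $Y'$.

Where the blocks of $x$ have norm $1$, we have
\[|S_\alpha|\le p^{Cm}w^m,\qquad |x^{m\beta}S_\alpha-x^{m\alpha}S_\beta|\le p^{Cm}w^mJ^{\gamma m}.\]
For other $x$, homogeneity multiplies these bounds by a high power of $\nm{\mathbf x_1}\nm{\mathbf x_2}$, since $d_0$ is large. This power absorbs the denominators in $w^m$ and $J^{\gamma m}$. Hence $S_\alpha\in\mathcal R$ has degree at most $Cm$, and (ii) holds. Property (i) holds by construction. Property (iii) follows by evaluating at the point $q$ of Step 4, with $|x^\alpha(q)|=1$.
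\end{proof}

\section{A zero estimate}\label{sec:zero}

Let $\pi:V\to\A^\nu$ be a finite linear projection with coefficients in $\Z$. Let $b_1,\dots,b_k$ be $\nu$-tuples of variables and put $b_0=\pi(x)$. In $\mathcal R_\pi=K[V][b_1,\dots,b_k]^+$, fix roots of all entries $b_{j,i}$, and set $\wt\pi=\sum[b_j]u_j$. Degrees are taken over $K[b_0,\dots,b_k]$, and $\nm Q$ denotes the supremum of $|Q|$ over the points where all $\nm{b_j}\le1$.

\begin{proposition}\label{zero}
Given $k$ and $D,\epsilon>0$, there are $M$ and a dense Zariski open $U\subseteq V^M$ with the following property. Let $(y_l)\in U$ with $\nm{y_l}\le1$. Then there is no sequence of data $(\delta,\Lambda,m,Q,\wt p_1,\dots,\wt p_M)$ such that
\begin{enumerate}[label=(\roman*)]
\item $\delta=o(\Lambda)$, $\wt p_l\in\BB^\nu$ and $\nm{\theta(\wt p_l)-\pi(y_l)}\le p^{-\Lambda}$;
\item $Q\in\mathcal R_\pi$ has degree at most $Dm$, and $\nm Q=1$;
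\item uniformly for $0\le s\le\Lambda$, we have $\log|Q(q)|\le m(-\epsilon s+o(\Lambda))$ at every point $q$ such that, for some $l$,
\[\nm{x(q)-y_l}\le p^{-s}\quad\text{and}\quad\nm{\wt\pi(q)-\wt p_l}\le p^{-s}.\]
\end{enumerate}
\end{proposition}

We call the points in (iii) \emph{$s$-special}. We shall eliminate the variables one at a time by taking resultants of Galois conjugates. The first lemma treats the case where no variables are left. The second will show that the resultants are not too small.

\begin{lemma}\label{zerobase}
Proposition \ref{zero} holds for $k=0$.
\end{lemma}
\begin{proof}
If the $e_i$ are the coefficients of the minimal polynomial of $Q$ over $K(V)$, then $\nm Q=\max\nm{e_i}^{1/i}$. Replacing $(Q,m)$ by a suitable $(e_i,im)$, we may assume $Q\in K(V)$.

A general complete intersection curve in $V$ cut out by hypersurfaces of degree $d$ is irreducible of degree $O(d^{\nu-1})$. It can be made to pass through $d^\nu/C$ general points. So for suitable $M$, through $M+1$ general points of $V$ there passes an irreducible curve whose degree with respect to $\pi$ is at most $\epsilon M/4D$. Let $U$ be the projection to $V^M$ of a dense open set of such tuples of distinct smooth points.

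The norm $\nm Q$ is attained at one of the finitely many extensions to $K(V)$ of the Gauss valuation of $K(\pi)$. Over a complete algebraically closed extension of this valued field, the generic point of $V$ becomes a point $y_0$. Take a curve as above through $y_0,y_1,\dots,y_M$. Lift these points to its smooth projective model, and let $H$ be the polar divisor of $\pi$ there.

By Riemann--Roch there are integers $e,e'\ge1$ with $e/e'\le\epsilon/2D$, and a function $\varphi$ with $\mathrm{div}\,\varphi\ge e'H-e\sum_{l\ge1}y_l$ and $\varphi(y_0)\ne0$. These do not depend on $Q$. Taking $D$ to be an integer, we see that $Q^{e'}\varphi^{Dm}$ has poles only at $y_1,\dots,y_M$. Apply the maximum principle outside discs of radius $p^{-\Lambda}/C$ around these points. This gives
\[0=\log|Q(y_0)|\le m(-\epsilon\Lambda+o(\Lambda))+m(\epsilon\Lambda/2+C),\]
which is impossible.
\end{proof}

\begin{lemma}\label{orbit}
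Let $E_0\supseteq K$ be a valued field and let $E$ be the henselization of $E_0(b)$ for the Gauss valuation. Let $G$ be a subgroup of finite index in the absolute Galois group of $E$, assumed open. Let $c:G\to\Z_p$ be the Kummer character of $b$, and let $\omega\in\OO_K$ be non-zero. Let $G$ act on $\overline E$ by $\sigma*\beta=\sigma\beta+c(\sigma)\omega b$. Then for all $\alpha,\beta\in\overline E$,
\[\int_G\log^+\frac1{|\alpha-\sigma*\beta|}\,d\sigma\le\log\frac1{|\omega|}+C,\]
where the Haar measure has mass one and $C$ depends only on $p$ and the index of $G$.
\end{lemma}
\begin{proof}
The action is isometric. Let $G'$ be the stabilizer of the closed ball of radius $\rho$ around $\beta$. Let $E'$ be its fixed field and put $e=[E':E]$. By Ax's theorem \cite{Ax}, $\beta$ is within $p^2\rho$ of an element of $E'(b^{1/p^\infty})$. Let $\beta'$ be the trace of this element to $E(b^{1/p^\infty})$, taken through an extension of degree $e'\le e$. For $\sigma\in G'$ we obtain
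\[|\sigma\beta'-\beta'+e'c(\sigma)\omega b|\le p^2\rho.\]
The projection $E(b^{1/p^\infty})\to E$ which discards non-integral powers of $b$ is Galois invariant and does not increase absolute values. Hence $|e'c(\sigma)\omega|\le p^2\rho$. As $c(G')$ has index at most $e$ in $\Z_p$, we get $\rho\ge|\omega|/(pe)^2$.

The set of $\sigma$ with $|\alpha-\sigma*\beta|\le\rho$ is empty or a coset of $G'$. So it has measure at most $C(\rho/|\omega|)^{1/2}$. Integrating in $\log\rho$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{zero}]
We allow each row $i$ to have its own length $k_i\le k$. Only the $b_{j,i}$ with $j\le k_i$ then occur, and the $i$-th coordinate of the condition on $\wt\pi$ is imposed modulo $\Fil^{k_i+1}$. By Lemma \ref{zerobase}, it suffices to lower one $k_i=j\ge1$ by one, with new constants $D,\epsilon$ depending only on the old ones.

Write $a=b_{j,i}$ and $b=b_{j-1,i}$. Being special does not depend on the roots of $a$. So, passing to a coefficient of a minimal polynomial as before, we may assume that $Q=\sum q_ra^r$ is a polynomial in $a$ whose coefficients are algebraic functions of the other variables. We may also assume that $m\to\infty$, that $\epsilon\le1\le D$, and, after multiplying by $a^m$, that $a^m$ divides $Q$.

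\medskip\noindent\emph{Truncation.} Let $d(s)\in[m,Dm]$ be the largest $r$ with $\nm{q_r}\ge p^{-sm}$. This is non-decreasing in $s$. By the pigeonhole principle there are integers $s_1=o(s_2)$, with $s_2\le\Lambda$, such that $d(s_2)-d(s_1)=o(m)$, and such that both $\delta$ and the error $o(\Lambda)$ in (iii) are $o(s_1)$. Put $d=d(s_2)+1$. Discard the terms of $Q$ of degree at least $d$, and add $p^{s_2m}a^d$. Then (iii) still holds with $\Lambda=s_2$.

Choose an extension $|\cdot|_*$ of the Gauss valuation with $|q_{d(s_1)}|_*\ge p^{-s_1m}$. Let $\alpha_1,\dots,\alpha_d$ be the roots of $Q$ and put $h_r=\log^+|\alpha_r|_*$. By the Newton polygon, the sum of all $h_r$ is at most $s_2m$, and the sum of all but the largest $d-d(s_1)$ of them is at most $s_1m$. Hence
\begin{equation}\label{large}
\sum_{r,r'}\min(h_r,h_{r'})\le2ds_1m+(d-d(s_1))s_2m=o(s_2m^2).
\end{equation}

\noindent\emph{Monodromy.} Consider the field generated by $K(V)$, by $b$, and by the $p$-power roots of all remaining $b_{j',i'}$ other than $b$. Let $G$ be the decomposition group of $|\cdot|_*$ over this field. It is as in Lemma \ref{orbit}, with index at most $\deg\pi$.

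An element $\sigma\in G$ multiplies $[b]$ by $[\varepsilon]^{c(\sigma)}$, where $\varepsilon$ is a compatible system of primitive $p$-power roots of unity. Since $\theta(([\varepsilon]-1)/\xi)$ has absolute value $p^{-1/(p-1)}$, we have
\[[\varepsilon]^c[b]u_{j-1}\equiv[b]u_{j-1}+[c\omega b]u_j\pmod{\Fil^{j+1}},\qquad \log\frac1{|\omega|}=(2j-1)\delta+\frac1{p-1}.\]
Therefore $Q^\sigma(a)=(\sigma Q)(a-c(\sigma)\omega b)$ satisfies the same bounds as $Q$, including (iii). Its roots are the $\sigma*\alpha_r$.

\medskip\noindent\emph{Lower bound for the resultant.} Put $Q_1=\mathrm{Res}_a(Q,Q^\sigma)$. It has degree $O(D^2m^2)$, and $\nm{Q_1}\le1$. For each pair of roots,
\[\log|\alpha_r-\sigma*\alpha_{r'}|_*-h_r-h_{r'}\ge-2\min(h_r,h_{r'})-\log^+\frac1{|\alpha_r-\sigma*\alpha_{r'}|_*}.\]
The Gauss norm of $Q$ for $|\cdot|_*$ is at least $p^{-s_1m}$. By \eqref{large} and Lemma \ref{orbit}, some $\sigma$ therefore has
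\[\log\nm{Q_1}\ge-2ds_1m-o(s_2m^2)-O(\delta d^2)=-o(s_2m^2).\]

\noindent\emph{Upper bound for the resultant.} Let $q$ be $s$-special for the shortened rows, with $s\le s_2$. There is $a_0\in\OO_K$ such that $(q,a)$ is $s$-special whenever $|a-a_0|\le p^{-s}$. By Cauchy's inequality, the first $\lfloor\epsilon m/2\rfloor$ Taylor coefficients at $a_0$ of both $Q(q,\cdot)$ and $Q^\sigma(q,\cdot)$ are at most $p^{m(-\epsilon s/2+o(s_2))}$. All their coefficients are at most $1$. So $\lfloor\epsilon m/2\rfloor$ columns of the Sylvester matrix have this small size, and
\[\log|Q_1(q)|\le m^2(-\epsilon^2s/5+o(s_2)).\]
After dividing $Q_1$ by a constant of absolute value $\nm{Q_1}$, we have the required sequence, with $m^2$ in place of $m$ and $s_2$ in place of $\Lambda$.
\end{proof}

\section{The degeneracy theorem}\label{sec:proof}

\begin{theorem}\label{main}
Let $X$ be a smooth projective variety of general type over $\C_p$. There is no Zariski dense foliated entire curve $f:\Gm\to X^\an$.
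\end{theorem}

Suppose that $f$ exists. The contradiction is reached in three steps.
\begin{description}
\item[Step 1:] The auxiliary functions are small at jets near the lifted curve. This uses their negative twist and a maximum principle.
\item[Step 2:] The three circles theorem gives such an estimate at every scale.
\item[Step 3:] Restricting to jets of $V$ gives a function forbidden by the zero estimate.
\end{description}

\subsection{Preliminary choices}
Take $k,\gamma,\gamma',\mathbf d$ from Proposition \ref{aux}. Fix the following data on $V$, and include all their coefficients in $\mathcal S$.

First, fix $m_0\ge1$ and a non-zero section $\sigma$ of $\OO(m_0\mathbf d-(1,1))$ on $X$.

Second, fix finitely many projections $\pi$ as in Section \ref{sec:zero}, each with a polynomial $h$. We require that on $\{h\ne0\}$ some $N-\nu$ of the $F_l$ generate the ideal of $V$ and, together with $\pi$, have invertible Jacobian. We also require that these open sets cover the part of $V$ with non-zero blocks.

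Third, fix polynomial vector fields $Z_1,\dots,Z_\nu$ on $\A^N$ that are tangent to $V$ and generically span its tangent space. We take them with integral coefficients, with $Z_iF_l\in\sum\OO_K[x]F_{l'}$, and homogeneous of a common weight $\mathbf e\ge(1,1)$ for the torus action. For $r\in B^\nu$ with $\nm r\le p^{-2}$, let $\Theta_r$ be the composite of the flows $\exp(r_i\iota(Z_i))$. It maps $\BB^N$ to itself, does not increase $\nm{\wt F}$, and satisfies
\begin{equation}\label{flow}
\Theta_r([c]\cdot\wt x)=[c]\cdot\Theta_{[c]^{\mathbf e}r}(\wt x).
\end{equation}
Its reduction by $\theta$ preserves the norm of each block.

Now take the sequence of Proposition \ref{lift} and double $\delta$. By \eqref{rescale}, the lifts $\wt g$ and $\wt y$ of that proposition are then within $p^{-\delta/2}$ of Teichm\"uller lifts, and Section \ref{sec:aux} applies. Let $m$, $S_\alpha$ and $\MM$ be given by Proposition \ref{aux}.

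\begin{lemma}\label{maximum}
Let $x$ be an $N$-tuple in $\OO(\mathcal A_L)^+$ with $\max(\nm{\mathbf x_i},p^{-\lambda})=\max(\nm{\mathbf g_i},p^{-\lambda})$ for $i=1,2$. Let $S'_\alpha\in\OO(\mathcal A_L)^+$ satisfy
\[|S'_\alpha|\le p^{Cm},\qquad|x^{m\beta}S'_\alpha-x^{m\alpha}S'_\beta|\le p^{(C-\gamma\lambda)m}.\]
Suppose that $\log|S'_\alpha|\le\MM$ above the two boundary points. Then above $\Delta$, for any $\alpha$ maximizing $|x^\alpha|$,
\[\log|S'_\alpha/x^{m\alpha}|\le\MM+o(\tau)m.\]
This holds for the monomials of any fixed bidegree, any fixed $\gamma'<\gamma$, and any $m$ and $\MM$ with $\MM\ge-(C+\gamma'\lambda)m$.
\end{lemma}
\begin{proof}
We work on a finite cover of $\mathcal A_L$. Put $P_\alpha=S'_\alpha/x^{m\alpha}$, and use it on the open set where $|x^\alpha|>p^{-1}\max_\beta|x^\beta|$. Let $\kappa=(\gamma-\gamma')/3$. Consider the region $\{\psi\ge-\kappa'\lambda\}$, for a constant $\kappa'>0$ so small that on it
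\[\log|P_\alpha|\le\kappa\lambda m,\qquad\log|P_\alpha-P_\beta|\le(\kappa-\gamma)\lambda m<\MM-\kappa\lambda m.\]
For any $A\ge0$, the function
\[u=\max(\log|P_\alpha|+Am\chi,\ \MM-\kappa\lambda m)\]
is then independent of $\alpha$, and subharmonic in the interior of this region. Above the boundary points of $\mathcal A_L$ we have $u\le\MM$. Where $\psi=-\kappa'\lambda$, Proposition \ref{lift}(iv) gives $\chi\le-\kappa'\lambda/2$. So $u\le\MM$ there too, if $A$ is a large constant. By the maximum principle $u\le\MM$ on the whole region. The region contains the points above $\Delta$, where $\chi=o(\tau)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Choose $t_1,\dots,t_M\in\Delta(K)$ and points $y_l\in V$ above $f(t_l)$ with blocks of norm $1$. Such tuples are Zariski dense in $V^M$. So we may assume that $\sigma$ and all the $h$ are non-zero at the $y_l$, and that the $Z_i$ span the tangent spaces there. We may also assume that $(y_l)$ lies in the open sets given by Proposition \ref{zero} for all our projections, with the constants $D,\epsilon$ found below. Those constants will not depend on $M$ or on the $y_l$.

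By Proposition \ref{lift}(iii) and Lemma \ref{newton}, at a point above $t_l$ the value of $\wt g$ is within $p^{-\lambda}$ of $[c_l]\cdot\wt y_l$. Here $\wt y_l\in\wt V(B)$ is within $p^{-\delta/2}$ of $[y_l]$, and $\nm{\theta(\wt y_l)-y_l}\le p^{-\lambda}$. Write $|c_l|=(p^{-\tau_1},p^{-\tau_2})$, so that $\tau_1+\tau_2=\tau$ and $\tau_i\ge0$.

\medskip\noindent\emph{Step 1.} For monomials $x^\alpha$ of high bidegree, the sections $x^\alpha\sigma$ extend to polynomials. Apply Lemma \ref{maximum} to their values at $x=g$, with $m=1$, $\gamma=1$, $\gamma'=0$ and $\MM$ constant. Since $\sigma(y_l)\ne0$, we get
\begin{equation}\label{big}
m_0(d_1\tau_1+d_2\tau_2)\ge\tau-o(\tau),\qquad\text{where }\mathbf d=(d_1,d_2).
\end{equation}

Put $\Lambda=(e_1+e_2)\tau$, where $\mathbf e=(e_1,e_2)$. Let $q$ be a point of $\mathcal R$ with
\begin{equation}\label{near}
\wt x(q)=\Theta_r(\wt y_l)+\beta,\qquad\nm\beta\le p^{-\lambda},
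\end{equation}
and suppose first that $\nm r\le p^{-\Lambda}$. By \eqref{flow}, the scaled point $c_l\cdot q$ satisfies
\[\wt x(c_l\cdot q)=\Theta_{r'}(\wt g(t_l))+\beta',\qquad \nm{r'}\le p^{-\tau},\quad\nm{\beta'}\le p^{-\lambda}.\]
Apply Lemma \ref{through} to the $B$-function $\Theta_{r'}(\wt g)+\beta'$, with precision $p^{-\lambda}$. We get $\phi:\mathcal R\to\OO(\mathcal A_L)^+$ passing through $c_l\cdot q$ above $t_l$.

Along $\phi$ we have $\nm{\wt x}\le1$ and $\nm{\wt F(\wt x)}\le p^{-\lambda}$. By Lemma \ref{newton}, applied to $\Theta_{r'}(\wt g)$, the points above almost all residue classes of the boundary circles are sent into $\mathcal U_\lambda$. So Lemma \ref{maximum} applies to $\phi(x)$ and the $\phi(S_\alpha)$. For $\alpha$ with $|x^\alpha(q)|=1$, homogeneity gives
\[\log|S_\alpha(q)|+m(d_1\tau_1+d_2\tau_2)\le\MM+o(\tau)m.\]
Proposition \ref{aux}(ii) and (iii) extend this bound to all $\alpha$, since $\tau=o(\lambda)$. By \eqref{big},
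\begin{equation}\label{small}
\log|S_\alpha(q)|\le\MM-\epsilon\Lambda m,\qquad\epsilon=\frac1{2m_0(e_1+e_2)}.
\end{equation}

\noindent\emph{Step 2.} Now let $q$ satisfy \eqref{near} with $\nm r\le p^{-s}$, where $2\le s\le\Lambda$ is rational. Consider $\Theta_{[\zeta]r}(\wt y_l)+\beta$ as a $B$-function on the annulus $s-\Lambda\le\log|\zeta|\le s-2$. Use Lemma \ref{through} to pass through $q$ above $\zeta=1$. All the resulting points lie in $\mathcal U_\lambda$, and \eqref{small} holds above the inner circle. Apply the three circles theorem to the coefficients of the minimal polynomial of $\phi(S_\alpha)$. It gives
\begin{equation}\label{scales}
\log|S_\alpha(q)|\le\MM-\epsilon(s-2)m.
\end{equation}

\noindent\emph{Step 3.} Choose $q_*\in\mathcal U_\lambda$ and $\alpha$ with $\log|S_\alpha(q_*)|\ge\MM-1$. Write $\wt x(q_*)=\wt x_*+\beta$, with $\wt x_*\in\wt V(B)\cap\BB^N$ and $\nm\beta\le p^{-\lambda}$. One of our pairs $(\pi,h)$ has $|h(\theta\wt x_*)|\ge1/C$. Passing to a subsequence, we may assume it is always the same pair.

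At each point $q$ of $\mathcal R_\pi[1/h]$ there is a unique $\Xi(q)\in\wt V(B)$ lifting $x(q)$ with $\pi(\Xi(q))=\wt\pi(q)$. It is obtained from $[x]$ by $k$ steps of Newton's iteration, using Teichm\"uller lifts of the entries of the inverse Jacobian. Thus $\Xi$ is a $B$-function of type
\[\Gamma=|h|^{-C_1}\max(1,\nm{b_0},\dots,\nm{b_k})^{C_2},\]
where $C_1$ and $C_2$ depend only on $V,\pi,h$ and $k$. We may assume $\Gamma\ge1$. Expanding $\pi(\wt x_*)$ in digits gives a point $q_0$ with all $\nm{b_j}\le1$ and $\Xi(q_0)=\wt x_*$.

Apply Lemma \ref{through} to $\Xi+\beta$, $q_0$ and $q_*$, with $e=2\lambda$. For a suitable constant $C_3$, the function
\[Q=h^{C_3m}\phi(S_\alpha)\]
lies in $\mathcal R_\pi$ and has degree at most $Dm$, where $D$ depends only on the data fixed on $V$. Evaluating at $q_0$ gives $\log\nm Q\ge\MM-Cm$.

Put $\wt p_l=\pi(\wt y_l)$, and let $q$ be $s$-special with $C\le s\le\Lambda$. The derivative of $r\mapsto\pi(\Theta_r(\wt y_l))$ at $0$ has an inverse of bounded norm, because $\wt y_l$ is close to $[y_l]$. By the inverse function theorem, and since $\pi$ is \'etale at $y_l$, we have $\Xi(q)=\Theta_r(\wt y_l)$ with $\nm r\le p^{C-s}$. So the point $q\phi$ satisfies \eqref{near}, and \eqref{scales} gives
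\[\log|Q(q)|\le\log\nm Q+m(-\epsilon s+C).\]
For $s\le C$ this bound is trivial. Since $\delta=o(\Lambda)$, this contradicts Proposition \ref{zero}. \qed

\subsection{Surfaces}
We use the following theorem of Green--Griffiths and Demailly (\cite{GG}, \cite[Theorem 0.5 and Corollary 3.4]{Dem}). On a smooth projective variety of general type in characteristic zero, there is a non-zero jet differential that is invariant under reparametrization and has values in the dual of a very ample line bundle.

\begin{corollary}\label{surfaces}
Every entire curve on a smooth projective surface $X$ of general type over $\C_p$ lies in a rational or elliptic curve.
\end{corollary}
\begin{proof}
Suppose that $f$ is Zariski dense, and take a jet differential as above, with values in $A^{-1}$. It vanishes along $f$ by the usual logarithmic derivative argument (compare \cite{CR}), which we recall. Evaluate it using the derivation $t\,d/dt$. This derivation has norm at most $1$ at each point of the skeleton. So the resulting section of $f^*A^{-1}$ is bounded there. If it were non-zero, the logarithm of its norm would be a convex function of $\log|t|$ that is bounded above, hence constant. But its Laplacian dominates the curvature of $f^*A$, which is non-zero.

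In \'etale coordinates $v,y$ on $X$, an invariant jet differential is a power of $v'$ times a non-zero polynomial over $K(X)$ in the $d^jy/dv^j$. So these derivatives are algebraically dependent over $f^*K(X)$, and $f$ is foliated. This contradicts Theorem \ref{main}.

Hence $f$ factors through the normalization of an algebraic curve. That normalization has genus at most one by \cite[\S4.5]{Ber}; see also \cite{Che}.
\end{proof}

\begin{corollary}\label{groupless}
Let $X$ be a proper groupless variety of dimension at most two over $\C_p$. Every analytic map from a connected algebraic group to $X^\an$ is constant.
\end{corollary}
\begin{proof}
By \cite[\S2]{JV} it suffices to exclude an entire curve $f$. We may replace $X$ by the Zariski closure of its image. As $X$ contains no rational or elliptic curve, it is then a surface, and $f$ lifts to a projective resolution $X'$. By Corollary \ref{surfaces}, $X'$ is not of general type. By the classification of surfaces \cite{BHPV}, it is either covered by curves of geometric genus at most one, or birational to an abelian surface. The first case is impossible. In the second case, the rational map from the abelian surface to $X$ is a morphism, because $X$ has no rational curves. This contradicts grouplessness.
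\end{proof}

\end{document}
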